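\documentclass[a4paper]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage{hyperref}
\usepackage{thm-restate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}

\title[Stable collapse of aggregation patches]{Stable collapse of aggregation patches onto smooth skeletons and a classification of the limit measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

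\begin{document}

\begin{abstract}
We prove, in every dimension $d\ge2$, that the smooth collapse of an aggregation patch onto an embedded $(d-1)$-dimensional disk is stable under perturbations of the initial domain. No symmetry or analyticity is assumed. In particular, every smooth patch close to a non-circular ellipse collapses onto a smooth arc. We also classify these collapses: any smooth embedded disk, with any smooth positive density vanishing like a square root at its rim, is the limit of exactly one of them. The corresponding initial domains are dense in measure among all patches. The proofs rest on the theorem of Ferrers and Dyson on potentials of ellipsoids.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A patch is a solution of an active scalar equation which is, at each time, the characteristic function of a domain. One would like to know whether its boundary remains regular and what shape it eventually takes. For the aggregation equation with Newtonian potential the first question is by now well understood. This paper deals with the second one.

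Let $d\ge2$ and let $N$ be the fundamental solution of the Laplacian in $\R^d$. We study the problem
\begin{equation}\label{transport}
\begin{cases}
\partial_t\rho+v\cdot\nabla\rho=0,\\
v(\cdot,t)=K*\rho(\cdot,t),\qquad K=-\nabla N,\\
\rho(\cdot,0)=\chi_{D_0},
\end{cases}
\end{equation}
with $D_0$ bounded. Its solution is $\chi_{D_t}$, where $D_t=X_t(D_0)$ and $X_t$ is the flow of $v$. Since $\operatorname{div}v=-1$ in the patch, $|D_t|=e^{-t}|D_0|$. In the time variable $s=1-e^{-t}$, the density $e^t\chi_{D_t}$ is the unique bounded solution \cite{BLL} of
\begin{equation}\label{divform}
\partial_s\rho+\operatorname{div}\bigl(\rho\,(K*\rho)\bigr)=0
\end{equation}
with datum $\chi_{D_0}$, and it blows up at $s=1$. The bound $|v|\le C|D_t|^{1/d}$ shows that $X_t$ converges uniformly as $t\to\infty$. Hence $e^t\chi_{D_t}\,\diff x$ converges weakly to a measure $\mu$, which we call the \emph{limit measure}. Its support is the \emph{skeleton} of the patch.

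The regularity theory for \eqref{transport} goes back to that of vortex patches, for which Chemin \cite{Ch} and Bertozzi and Constantin \cite{BC} showed that $C^{1,\alpha}$ boundaries stay $C^{1,\alpha}$. Bertozzi, Garnett, Laurent and Verdera \cite{BGLV} obtained the same conclusion for aggregation patches in all dimensions. Recently, Cantero and Maga\~na \cite{CM} proved that planar aggregation patches also preserve $C^2$ regularity, which vortex patches do not \cite{KL}. These results concern bounded intervals of $t$ and do not reach the collapse.

Much less is known about the skeleton. Bertozzi, Laurent and L\'eger \cite{BLL} computed that a non-circular ellipse collapses onto a segment, with the semicircle law as limit measure, and their simulations in two and three dimensions indicate that patches typically collapse onto sets of codimension one. The closest earlier theorem is due to Hmidi and Li \cite{HL}. They treat planar patches $\{|x_2|\le f(x_1)\}$, with $f$ compactly supported and small in $C^{1,\alpha}(\R)$, and prove collapse onto segments of the axis of symmetry. These patches end in cusps, and the symmetry prescribes the line which contains the skeleton. In dimension one, where trajectories are explicit, Cantero and Orobitg \cite{CO} described the limit measures and solved the inverse problem. As far as we know, for $d\ge2$ the ellipsoids were the only smooth domains diffeomorphic to a ball known to collapse onto a hypersurface, and their stability was open.

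To state our results, write $x=(x',x_d)$ and let $B\subset\R^d$ and $B'\subset\R^{d-1}$ be the closed unit balls. A \emph{parametrization} of a domain $D$ is a $C^\infty$ embedding $Z:B\to\R^d$, with $\det\nabla Z>0$, which maps the open ball onto $D$. We say that $D_0$ \emph{collapses regularly} if it has a parametrization $Z_0$ such that $Z(t)=X_t\circ Z_0$ satisfies
\begin{equation}\label{regular}
\int_0^\infty\|\partial_tZ\|_{C^k(B)}\,\diff t<\infty\quad\text{for every }k,
\qquad\lim_{t\to\infty}Z(x,t)=\gamma(x'),
\end{equation}
where $\gamma:B'\to\R^d$ is a smooth embedding. The skeleton is then the smooth hypersurface $\gamma(B')$, and
\begin{equation}\label{measure}
\mu=\gamma_\#\Bigl(g(x')\sqrt{1-|x'|^2}\,\diff x'\Bigr),\qquad g\in C^\infty(B'),\quad g>0 .
\end{equation}
Any measure of this form, with $\gamma$ a smooth embedding, will be called \emph{regular}. Our main result says that regular collapse is an open condition.

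\begin{restatable}[Stability of the collapse]{theorem}{stability}\label{thm:stability}
Let $d\ge2$. There is an integer $k_*=k_*(d)$ with the following property. Let $D_0$ collapse regularly, with $Z_0$, $\gamma$, $g$ as in \eqref{regular} and \eqref{measure}, and let $\eta>0$. Then every domain with a parametrization sufficiently close to $Z_0$ in $C^{k_*}(B)$ collapses regularly, and its limit measure is given by a pair $(\tilde\gamma,\tilde g)$ within distance $\eta$ of $(\gamma,g)$ in $C^2(B')$. This applies, in particular, when $D_0$ is an ellipsoid with a unique shortest axis.
\end{restatable}

The convergence in \eqref{regular} always takes place at the rate $(1+t)e^{-t}$ in every $C^k$ (Proposition~\ref{prop:profile}). It is natural to ask next which regular measures occur. All of them do.

\begin{restatable}[Classification]{theorem}{classification}\label{thm:classification}
Every regular measure is the limit measure of exactly one regularly collapsing domain.
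\end{restatable}

For instance, every smooth simple arc in the plane, however coiled, is the skeleton of a smooth Jordan domain, and all nearby domains collapse onto nearby arcs. Theorem~\ref{thm:classification} also implies that these domains are not confined to a neighborhood of any special shape.

\begin{restatable}[Density]{theorem}{density}\label{thm:density}
For every bounded measurable set $E\subset\R^d$ and every $\eta>0$ there is a regularly collapsing domain $D_0$ with $|D_0\,\triangle\,E|<\eta$.
\end{restatable}

Not every smooth patch collapses regularly. A planar patch with three-fold symmetry cannot, since no arc has that symmetry. We do not describe the branched skeletons seen in \cite{BLL}, and we do not prove that every skeleton has dimension at most $d-1$.

The difficulty in Theorems~\ref{thm:stability} and~\ref{thm:classification} is that a thin patch is close to an ill-posed problem. Take a flat strip of half-width $h=e^{-t}$ and modulate its width with wave number $n$. At the linear level, the relative amplitude grows at the rate
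\[
\tfrac12\bigl(1-e^{-2nh}\bigr).
\]
For $nh\ll1$ this is proportional to $n$, as in the Kelvin--Helmholtz instability; compare the results for thin analytic vortex layers in \cite{BP,EFM}. However, the rate never exceeds $\frac12$. We prove a nonlinear counterpart of this fact: all Sobolev norms of the flow grow at most exponentially, with a rate independent of their order. Since the velocity decays exponentially in the uniform norm, interpolation then yields convergence in $C^\infty$. (Interpolation with a decaying norm is also used in \cite{HL}.)

The estimate has to hold up to the rim, where the two faces of the patch meet and the curvature is of order $e^{2t}$. We achieve this by using polynomial degree in place of frequency. Ferrers \cite{Fe} and Dyson \cite{Dy} found that a polynomial density on an ellipsoid has a polynomial interior potential. This property does not deteriorate as the ellipsoid flattens, and we show that it survives approximately under arbitrary smooth deformations. Our splitting into low and high degrees is modeled on Bony's paralinearization \cite{Bo}, and our changes of labels use the smoothing of the Nash--Moser method \cite{Mo2}.

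\subsection{Outline of the paper}
Section~\ref{sec:lagr} introduces the Lagrangian equation and treats ellipsoids. Section~\ref{sec:velocity} contains the estimates for the velocity, uniform in the thickness. In Section~\ref{sec:profile} we find the profile of a regular collapse. Theorem~\ref{thm:stability} is proved in Section~\ref{sec:stability}, and Theorems~\ref{thm:classification} and~\ref{thm:density} in Section~\ref{sec:general}.

\subsection{Notation, conventions and function spaces}
Functions on $B'$ are regarded as functions on $B$ independent of $x_d$, and $\nabla'$ is the gradient in $x'$. For $0<\eps\le1$ we put
\[
|x|_\eps=|(x',\eps x_d)|,\qquad\nabla_\eps=(\nabla',\eps^{-1}\partial_d),\qquad\ell=\eps\log(e/\eps).
\]
Whenever time is present, $\eps=e^{-t}$, and so $\ell=(1+t)e^{-t}$. We use two vertical averages,
\[
\bar f(x')=\frac12\int_{-1}^1f\bigl(x',\tau\sqrt{1-|x'|^2}\bigr)\,\diff\tau,\qquad
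Af(x)=\int_0^1f(x',\tau x_d)\,\diff\tau .
\]
Note that $\partial_d(x_dAf)=f$.

For real $n\ge0$, let $\cP_n$ be the space of polynomials of degree at most $n$, scalar or vector valued, and let $S_n$ be the orthogonal projection of $L^2(B)$ onto $\cP_n$. With $\Pi_0=S_0$ and $\Pi_n=S_n-S_{n-1}$, we define for integers $k\ge0$
\[
\|f\|_k^2=\sum_{n=0}^\infty(1+n)^{2k}\|\Pi_nf\|_{L^2}^2,\qquad
\|f\|_{k,\eps}=\|f\|_k+\eps^{-1}\|f-\bar f\|_k .
\]
The symbol $\|\cdot\|_\infty$ is reserved for the uniform norm. For $j\le k$,
\begin{equation}\label{smoothing}
\|S_pf\|_k\le(1+p)^{k-j}\|f\|_j,\qquad\|f-S_pf\|_j\le p^{j-k}\|f\|_k,\qquad
\|f\|_j\le\|f\|_0^{1-j/k}\|f\|_k^{j/k}.
\end{equation}
The map $f\mapsto\bar f$ is an orthogonal projection which preserves each $\cP_n$, so it commutes with $S_n$. Hence the first two inequalities also hold for the norms $\|\cdot\|_{k,\eps}$.

These are Sobolev norms on a sphere. Lift $f$ to $f^\sharp(x,z)=f(x)$ on $\mathbb S^{d+1}\subset\R^d\times\R^2$. The surface measure projects to $2\pi\,\diff x$, and the spherical polynomials of degree at most $n$ invariant under rotations of $z$ are exactly the lifts of $\cP_n$. Thus $\|f\|_k\simeq\|f^\sharp\|_{H^k}$, and in particular $\|f\|_\infty\le C\|f\|_d$. Throughout the paper,
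\[
r=d+3,\qquad L=2r+2 .
\]
The operators $\partial_j$ and $A$ map $\cP_n$ into itself, with norms at most $n^2$ and $1$ for the uniform norm on $B$. The first bound is Markov's inequality \cite{Ke}. Applying this to each $\Pi_nf$, we get
\begin{equation}\label{markov}
\|f\|_{C^1(B)}\le C\|f\|_r,\qquad\|\nabla f\|_k+\|Af\|_k\le C_k\|f\|_{k+r}.
\end{equation}
As $\|f\|_k\le C_k\|f\|_{C^k(B)}$, our norms define the usual topology of $C^\infty(B)$. Since $\bar f$ and $f-x_dA\partial_df$ do not depend on $x_d$, we also have
\begin{equation}\label{vertical}
\|\nabla_\eps f\|_\infty\le C\|f\|_{r,\eps},\qquad
\|f\|_{k,\eps}\le\|f\|_k+C_k\eps^{-1}\|\partial_df\|_{k+r}.
\end{equation}

Finally, Moser's inequalities \cite{Mo2} on the sphere give, for $k\ge r$,
\begin{equation}\label{moser}
\begin{gathered}
\|fh\|_k\le C_k\bigl(\|f\|_\infty\|h\|_k+\|f\|_k\|h\|_\infty\bigr),\qquad
\|F(f)\|_k\le C_k(1+\|f\|_k),\\
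\|f\circ\phi\|_k\le C_k\bigl(\|f\|_k+\|f\|_{C^1(B)}\|\phi\|_k\bigr).
\end{gathered}
\end{equation}
In the second one, $f$ takes values in a fixed compact set near which $F$ is smooth. In the third one, $\phi$ is a \emph{twist}, by which we mean a smooth map with $|\phi(x)|=|x|$ and $\|\nabla\phi-\Id\|_\infty\le\frac12$. A twist is injective and maps each sphere $|x|=\text{const}$ into, hence onto, itself. It is therefore a diffeomorphism of $B$, and $(x,z)\mapsto(\phi(x),z)$ is a diffeomorphism of $\mathbb S^{d+1}$ with bi-Lipschitz constant at most $2$.

\section{The Lagrangian equation}\label{sec:lagr}

We first record that smooth patches remain smooth for finite times. This follows from known results by the equivariance argument of Ebin and Marsden \cite{EM}.

\begin{prop}[Global smoothness]\label{prop:global}
Let $Z_0$ be a parametrization of $D_0$. Then $Z(t)=X_t\circ Z_0$ is defined for all $t\in\R$, is smooth on $B\times\R$, and is a parametrization of $D_t$.
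\end{prop}

\begin{proof}
Fix $0<\alpha<1$ and let $\mathcal O$ be the open set of bi-Lipschitz maps in $C^{1,\alpha}(\partial B;\R^d)$. By \cite[Theorem~1.2 and its proof]{BGLV}, the patch exists for all $t\in\R$, and $\varphi(t)=Z(t)|_{\partial B}$ is a global solution in $\mathcal O$ of the contour dynamics equation
\begin{equation}\label{CDE}\tag{CDE}
\partial_t\varphi(\xi)=\int_{\varphi(\partial B)}N(\varphi(\xi)-y)\,\nn(y)\,\diff\sigma(y),
\end{equation}
where $\nn$ is the outer normal. Lanza de Cristoforis and Rossi \cite{LR} proved that the single layer potential of $f\circ\varphi^{-1}$ on $\varphi(\partial B)$, composed with $\varphi$, is a real analytic function of $(\varphi,f)\in\mathcal O\times C^\alpha(\partial B)$ with values in $C^{1,\alpha}(\partial B)$. Since $\nn\circ\varphi$ depends smoothly on the first derivatives of $\varphi$, the right-hand side of \eqref{CDE} is a smooth vector field on $\mathcal O$, and its flow is smooth.

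The datum $\varphi(0)\circ R$ depends smoothly on $R\in SO(d)$, and the corresponding solution is $\varphi(t)\circ R$. Thus $(R,t)\mapsto\varphi(Re_1,t)$ is smooth, and so $\varphi$ is smooth on $\partial B\times\R$. In $D_t$ the field $v$ is harmonic, with boundary values $\partial_t\varphi\circ\varphi^{-1}$. By Schauder theory it is smooth in $(x,t)$ up to the boundary, and then so is its flow on $\overline{D_0}$.
\end{proof}

Put $m=\det\nabla Z_0$. Changing variables in $K*\chi_{D_t}$, we obtain
\begin{equation}\label{LE}\tag{LE}
\partial_tZ=V(Z,m),\qquad\det\nabla Z=\eps m,
\end{equation}
where
\[
V(Z,m)(x)=\eps\int_BK\bigl(Z(x)-Z(y)\bigr)\,m(y)\,\diff y .
\]
We call $(Z,m)$ a \emph{solution}. Any parametrization may be prescribed at any time $T$, with $m=e^T\det\nabla Z(T)$. By uniqueness for \eqref{CDE} and for the trajectories, a family of parametrizations which satisfies \eqref{LE} in $C^\infty(B)$ on an interval extends to a unique solution on $\R$.

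The labels can be changed: if $\phi$ is an orientation preserving diffeomorphism of $B$, then
\begin{equation}\label{relabel}
\bigl(Z\circ\phi,\ (m\circ\phi)\det\nabla\phi\bigr)
\end{equation}
is a solution which describes the same patch. Also, $e^t\chi_{D_t}\,\diff x=Z(t)_\#(m\,\diff x)$. Therefore \eqref{regular} implies \eqref{measure}, with $g=2\bar m$.

The planar case of the next proposition is in \cite[Section~4.1]{BLL}.

\begin{prop}[Ellipsoids]\label{prop:ellipsoid}
An ellipsoid whose semi-axes satisfy $a_d<a_j$ for all $j<d$ collapses regularly.
\end{prop}

\begin{proof}
By the classical formula for the potential of an ellipsoid, the interior velocity is $-(I_1x_1,\dots,I_dx_d)$, where
\[
I_j=\frac{a_1\cdots a_d}2\int_0^\infty\frac{\diff u}{(a_j^2+u)\prod_i(a_i^2+u)^{1/2}},\qquad\sum_jI_j=1 .
\]
Hence $Z(x,t)=(a_1(t)x_1,\dots,a_d(t)x_d)$, with $\dot a_j=-I_ja_j$. For $j<d$,
\[
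\frac{\diff}{\diff t}(a_j-a_d)=\frac{a_1\cdots a_d}2\,(a_j-a_d)
\int_0^\infty\frac{(a_ja_d-u)\,\omega(u)}{[(a_j^2+u)(a_d^2+u)]^{3/2}}\,\diff u,
\]
where $\omega(u)=\prod_{i\ne j,d}(a_i^2+u)^{-1/2}$. If $\omega$ is replaced by a constant, the substitution $u\mapsto a_j^2a_d^2/u$ shows that the integral vanishes. Subtracting $\omega(a_ja_d)$ from the nonincreasing function $\omega$, we see that the integral is nonnegative. Thus $a_j(t)\ge a_j(0)-a_d(0)>0$. All the semi-axes decrease and their product tends to zero, so $a_d\to0$ and \eqref{regular} holds.
\end{proof}

\section{The velocity of a thin patch}\label{sec:velocity}

In this section $\eps\in(0,1]$ is a parameter, and we do not impose the relation $\det\nabla Z=\eps m$. A pair of smooth functions $(Z,m)$ is \emph{admissible}, with constant $M\ge1$, if
\[
\|Z\|_{L,\eps}+\|m\|_L\le M,\qquad m\ge\frac1M,\qquad\det\nabla Z>0,\qquad
|Z(x)-Z(y)|\ge\frac{|x-y|_\eps}M .
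\]
Constants may depend on $M$ and $d$, but never on $\eps$. By \eqref{vertical}, we also have $|Z(x)-Z(y)|\le C|x-y|_\eps$. We measure the distance between two pairs by
\begin{equation}\label{distance}
\delta=\|Z-\tilde Z\|_{r,\eps}+\|m-\tilde m\|_r .
\end{equation}
If $(Z,m)$ is admissible, $\|\tilde Z\|_{L,\eps}+\|\tilde m\|_L\le5M$, and $\delta$ is small in terms of $M$, then the whole segment between the two pairs is admissible with constant $5M$. By \eqref{smoothing}, this covers all the truncations by $S_p$ made below, once $p$ is large in terms of $M$.

The derivative of $V$ with respect to $Z$ is
\[
V'(Z,m)w\,(x)=\eps\int_B\nabla K\bigl(Z(x)-Z(y)\bigr)\bigl(w(x)-w(y)\bigr)\,m(y)\,\diff y .
\]

\begin{lemma}[Pointwise bounds]\label{lem:pointwise}
If the segment between $(Z,m)$ and $(\tilde Z,\tilde m)$ is admissible, then, with $\delta$ as in \eqref{distance},
\begin{gather*}
\|V(Z,m)\|_\infty\le C\ell,\qquad\|V(Z,m)-V(\tilde Z,\tilde m)\|_\infty\le C\ell\delta,\\
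\|V'(Z,m)w-V'(\tilde Z,\tilde m)w\|_\infty\le C\delta\|w\|_r .
\end{gather*}
\end{lemma}

\begin{proof}
For $h>0$ we have
\[
\int_{|z'|\le2}\frac{\diff z'}{(|z'|^2+h^2)^{(d-1)/2}}\le C\log\Bigl(e+\frac1h\Bigr),\qquad
\int_{\R^{d-1}}\frac{h\,\diff z'}{(|z'|^2+h^2)^{d/2}}=C .
\]
Take $h=\eps|x_d-y_d|$, integrate in $y_d$, and use $|z|\le|z|_\eps+|z_d|$. This gives
\begin{equation}\label{kernel}
\eps\int_B\frac{\diff y}{|x-y|_\eps^{d-1}}\le C\ell,\qquad
\eps\int_B\frac{|x-y|}{|x-y|_\eps^{d}}\,\diff y\le C .
\end{equation}
Now differentiate along the segment. We have $|\nabla^jK(Z(x)-Z(y))|\le C|x-y|_\eps^{1-d-j}$ for $j\le2$. The increments of $Z-\tilde Z$ and $w$ are bounded by $C\delta|x-y|_\eps$ and $C\|w\|_r|x-y|$, respectively. The three estimates follow from \eqref{kernel}.
\end{proof}

The following is the form of the Ferrers--Dyson theorem that we need.

\begin{lemma}[Polynomial potentials]\label{lem:FD}
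Let $j\ge1$ be odd. Let $Q(x,z)$ be a polynomial of total degree at most $n$, all of whose monomials have degree at least $j$ in $z$. Then the function
\[
B\ni x\longmapsto\int_B\frac{Q(x,y-x)}{|y-x|_\eps^{d-1+j}}\,\diff y
\]
belongs to $\cP_n$.
\end{lemma}

\begin{proof}
Let $Q=x^\alpha z^\beta$ and $i=|\beta|-j+1\ge1$. The kernel $k(z)=z^\beta|z|_\eps^{1-d-j}$ is homogeneous of degree $i-d$, and $k(-z)=(-1)^ik(z)$. For $|x|<1$ and $|\omega|=1$, let $R_-<0<R_+$ be the roots of
\[
R^2+2(x\cdot\omega)R+|x|^2-1=0 .
\]
Replacing $\omega$ by $-\omega$ turns $R_+$ into $-R_-$. In polar coordinates centered at $x$,
\[
\int_Bk(y-x)\,\diff y=\frac1i\int_{\mathbb S^{d-1}}k(\omega)R_+^i\,\diff\omega
=\frac1{2i}\int_{\mathbb S^{d-1}}k(\omega)\bigl(R_+^i+R_-^i\bigr)\,\diff\omega .
\]
By Newton's identities, $R_+^i+R_-^i$ is a polynomial in $x$ of degree at most $i$. Finally, $|\alpha|+i\le n$.
\end{proof}

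\begin{lemma}[Approximate conservation of degree]\label{lem:degree}
Let $(Z,m)$ be admissible with $Z,m\in\cP_p$, and let $w\in\cP_n$. For all $q\ge1$ and $j\ge0$,
\begin{align*}
\dist_{L^\infty}\bigl(V(Z,m),\cP_{(q+1)p}\bigr)&\le C_j\,\ell\,q^{-j},\\
\dist_{L^\infty}\bigl(V'(Z,m)w,\cP_{(q+1)p+n}\bigr)&\le C_j\,q^{-j}\|w\|_r .
\end{align*}
\end{lemma}

\begin{proof}
The quotient $\zeta=(Z(x)-Z(y))/|x-y|_\eps$ stays in a fixed compact annulus, and
\[
K(Z(x)-Z(y))=\frac{K(\zeta)}{|x-y|_\eps^{d-1}},\qquad
\nabla K(Z(x)-Z(y))=\frac{\nabla K(\zeta)}{|x-y|_\eps^{d}} .
\]
Cut $K$ off near the origin and apply Jackson's theorem. On the annulus, $K$ and $\nabla K$ are then within $C_jq^{-j}$ of polynomials of degree at most $q$, which we may take odd and even, respectively. By \eqref{kernel}, substituting these polynomials produces errors of the stated size.

Consider a homogeneous component $P_i$, of degree $i\le q$, of one of these polynomials. In the first case $i$ is odd, and the integrand is
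\[
P_i(Z(x)-Z(y))\,m(y)\,|x-y|_\eps^{1-d-i}.
\]
In the second case $i+1$ is odd, and the integrand is
\[
P_i(Z(x)-Z(y))\,(w(x)-w(y))\,m(y)\,|x-y|_\eps^{1-d-(i+1)}.
\]
The polynomial factors vanish on $y=x$ to order $i$ and $i+1$, respectively, so Lemma~\ref{lem:FD} applies.
\end{proof}

Given $k$ and a large $n$, we shall use this lemma with
\begin{equation}\label{pq}
p=n^{\frac{k+1}{k+2}},\qquad q=n^{\frac1{2(k+2)}},\qquad\text{so that}\qquad
p^{-k-2}=n^{-k-1},\quad(q+1)p=o(n).
\end{equation}
The factor $q^{-j}$ can then be made smaller than any power of $n$. Our first estimate shows that the velocity is small, at the price of some derivatives.

\begin{prop}[Smallness of the velocity]\label{prop:small}
For every admissible pair and every $k\ge0$,
\[
\|V(Z,m)\|_k\le C_k\,\ell\,\bigl(\|Z\|_{k+r+2,\eps}+\|m\|_{k+r+2}\bigr).
\]
In particular, $V(Z,m)$ is smooth on $B$ and $\|V(Z,m)\|_{C^1(B)}\le C\ell$.
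\end{prop}

\begin{proof}
Call $\Theta$ the quantity in parentheses, which is bounded below because $m\ge1/M$. The distance from $(Z,m)$ to $(S_pZ,S_pm)$ is at most $\Theta p^{-k-2}$. For large $n$, Lemmas~\ref{lem:pointwise} and~\ref{lem:degree} give
\[
\dist_{L^\infty}\bigl(V(Z,m),\cP_n\bigr)\le C_k\,\ell\,\Theta\,(1+n)^{-k-1}.
\]
For bounded $n$ this follows from $\|V\|_\infty\le C\ell$. The same bound holds for $\|\Pi_{n+1}V\|_{L^2}$, and we sum in $n$. The last assertion is the case $k=r$.
\end{proof}

For a map $Z$ such that $\nabla'Z$ has rank $d-1$, we define the normal vector $\nu_Z$ by
\[
\nu_Z\cdot\xi=\det(\partial_1Z,\dots,\partial_{d-1}Z,\xi).
\]
The \emph{density} of an admissible pair is the function $\varrho$ which vanishes outside $Z(B)$ and satisfies $\varrho\circ Z=\eps m/\det\nabla Z$. It is bounded in terms of $M$, and it equals $1$ on $Z(B)$ for a solution of \eqref{LE}.

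\begin{lemma}[The strain and the $L^2$ bound]\label{lem:L2}
For an admissible pair we have $\nabla V=-H\nabla Z$, where $H$ is a symmetric matrix and
\begin{equation}\label{strain}
H=(\varrho\circ Z)\,\frac{\nu_Z\otimes\nu_Z}{|\nu_Z|^2}+O(\ell).
\end{equation}
Moreover, the norm of $V'(Z,m)$ on $L^2(m):=L^2(B,m\,\diff x)$ is at most $\sup\varrho+C\ell$.
\end{lemma}

\begin{proof}
Let $u=N*\varrho$. Then $V=-\nabla u\circ Z$, so in the interior $H=\nabla^2u\circ Z$ is symmetric with trace $\varrho\circ Z$. By Proposition~\ref{prop:small}, $H\nabla'Z=-\nabla'V=O(\ell)$. Since $|(\nabla'Z)\xi'|\ge|\xi'|/M$, the restriction of $H$ to $\nu_Z^\perp$ is $O(\ell)$. Symmetry and the trace determine the remaining entries, which proves \eqref{strain}.

Put $W=w\circ Z^{-1}$. We apply the formula $\nabla^2(N*f)=\operatorname{p.v.}\nabla^2N*f+\frac1df\Id$ to $\varrho$ and to the components of $\varrho W$. The local terms cancel, and we find
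\[
(V'w)\circ Z^{-1}=-(\nabla^2u)W+\mathcal R(\varrho W),
\]
where $\mathcal R$ is the orthogonal projection of $L^2(\R^d;\R^d)$ with symbol $\xi\otimes\xi/|\xi|^2$. The operators $W\mapsto(\nabla^2u)W$ and $W\mapsto\mathcal R(\varrho W)$ are symmetric on $L^2(\varrho\,\diff x)$. Their numerical ranges lie in $[-C\ell,\sup\varrho+C\ell]$ and $[0,\sup\varrho]$, respectively. Hence their difference has norm at most $\sup\varrho+C\ell$.
\end{proof}

We come to the main estimate. It loses no derivatives, and its leading constant does not depend on the order. For a fixed $m$ and $k\ge1$, put
\[
E_n(f)=\dist_{L^2(m)}(f,\cP_n),\qquad[f]_k^2=\int_0^\infty n^{2k-1}E_n(f)^2\,\diff n .
\]
When $m=1$ we have $[f]_k^2=\frac1{2k}\sum n^{2k}\|\Pi_nf\|_{L^2}^2$. Hence $\|f\|_{L^2(m)}+[f]_k\simeq\|f\|_k$, with constants depending on $M$ and $k$.

\begin{prop}[Estimate without loss]\label{prop:noloss}
There is $C_0=C_0(M)$ with the following property. Let $(Y+\tau w,m)$ be admissible for $0\le\tau\le1$, let $\varrho_*$ be the supremum of the densities of these pairs, and let $\lambda=\varrho_*+C_0\ell$. Then $F=V(Y+w,m)-V(Y,m)$ satisfies, for every $k\ge L$,
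\begin{align}
\|F\|_{L^2(m)}&\le\lambda\|w\|_{L^2(m)},\label{L2lip}\\
[F]_k&\le\bigl(\lambda+\tfrac1{20}\bigr)[w]_k+C_k\Theta_k\|w\|_r,\label{noloss}
\end{align}
where $\Theta_k=\|Y\|_{k+L,\eps}+\|m\|_{k+L}$.
\end{prop}

\begin{proof}
We take for $C_0$ the constant in Lemma~\ref{lem:L2} corresponding to $5M$. Integrating that lemma along the segment gives \eqref{L2lip}.

Let $\eta>0$ be small and let $n\ge n_0$, where $n_0$ is large in terms of $M$, $k$ and $\eta$. Take $p,q$ as in \eqref{pq}, write $f_p=S_pf$, and put $T_\tau=V'(Y_p+\tau w_p,m_p)$. We pass from $Y$ to $Y+w$ through $Y+w_p$:
\begin{align*}
F&=\int_0^1V'(Y+\tau w_p,m)w_p\,\diff\tau+\int_0^1V'\bigl(Y+w_p+\tau(w-w_p),m\bigr)(w-w_p)\,\diff\tau\\
&=\int_0^1T_\tau w_p\,\diff\tau+T_1(w-w_p)+R .
\end{align*}
In the first integral the pair has been moved by a distance at most $\Theta_kp^{r-k-L}$. In the second one it has been moved by at most $Cp^{r-L}$, because $\|w\|_{L,\eps}\le2M$. By Lemma~\ref{lem:pointwise} and the choice $L=2r+2$,
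\[
\|R\|_\infty\le C\Theta_kp^{r-k-L}\|w\|_r+Cp^{r-L}p^{r-k}\|w\|_k
\le Cn^{-k-1}\bigl(\Theta_k\|w\|_r+\|w\|_k\bigr).
\]

Let $P$ be the best approximation of $w$ in $L^2(m)$ from $\cP_{(1-\eta)n}$. Then $\|P-w_p\|_r\le Cn^r\|w\|_0$. Since $(q+1)p\le\eta n$, Lemma~\ref{lem:degree} shows that
\[
\int_0^1T_\tau w_p\,\diff\tau+T_1(P-w_p)
\]
is within $C_kn^{-k-1}\|w\|_r$ of $\cP_n$. The remaining term is $T_1(w-P)$. As $p\to\infty$, we have $m_p/m\to1$ and $\nabla_\eps(Y_p+w_p)\to\nabla_\eps(Y+w)$ uniformly, at a rate depending only on $M$. By Lemma~\ref{lem:L2}, the norm of $T_1$ on $L^2(m)$ is therefore at most $\lambda+\eta$. Altogether,
\[
E_n(F)\le(\lambda+\eta)E_{(1-\eta)n}(w)+C_kn^{-k-1}\bigl(\Theta_k\|w\|_r+\|w\|_k\bigr),\qquad n\ge n_0,
\]
with $C_k$ independent of $n_0$. For $n<n_0$ we use \eqref{L2lip}. Integrating in $n$,
\[
[F]_k\le\frac{\lambda+\eta}{(1-\eta)^k}[w]_k+\frac{C_k}{n_0}\bigl(\Theta_k\|w\|_r+\|w\|_k\bigr)+Cn_0^k\|w\|_0 .
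\]
We obtain \eqref{noloss} by choosing first $\eta$ small and then $n_0$ large.
\end{proof}

\begin{cor}[Comparison of evolutions]\label{cor:gronwall}
Let $k\ge L$ and let $m$ be independent of time. Suppose that $Y(t)$ and $w(t)$ satisfy the hypotheses of Proposition~\ref{prop:noloss} on a time interval, with $M$ fixed, $\lambda\le\lambda_0$ and $\Theta_k\le\Theta$, and that
\[
\partial_tw=V(Y+w,m)-V(Y,m)+R .
\]
Then, for all $t,T$ in the interval,
\[
\|w(t)\|_k\le Ce^{\lambda_1|t-T|}\|w(T)\|_k+C\Bigl|\int_T^te^{\lambda_1|t-\tau|}\|R(\tau)\|_k\,\diff\tau\Bigr|,
\]
where $\lambda_1=\lambda_0+\frac1{10}$ and $C=C(M,k,\Theta)$.
\end{cor}

\begin{proof}
By interpolation, $C_k\Theta\|w\|_r\le\frac1{20}[w]_k+C'\|w\|_{L^2(m)}$. In the equivalent norm $[\,\cdot\,]_k+10C'\|\cdot\|_{L^2(m)}$, estimates \eqref{L2lip} and \eqref{noloss} bound $F$ by $\lambda_1$ times $w$. Now apply Gronwall's lemma.
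\end{proof}

\section{The profile of a regular collapse}\label{sec:profile}

Fix a smooth embedding $\gamma:B'\to\R^d$ and a smooth function $m_*>0$ on $B$. From now on, constants may depend on them. The model for the collapse is obtained by thickening the skeleton in the normal direction:
\[
Y_\eps=\gamma+\eps\,x_d\,(Am_*)\,\frac{\nu_\gamma}{|\nu_\gamma|^2},\qquad\text{so that}\qquad
\partial_dY_\eps=\eps\,m_*\frac{\nu_\gamma}{|\nu_\gamma|^2}.
\]
Clearly $\|Y_\eps\|_{k,\eps}\le C_k$. We work in the convex set of smooth pairs
\[
\cU_\eps=\bigl\{(Z,m):\ \|Z-Y_\eps\|_{L,\eps}+\|m-m_*\|_L\le\delta_0\bigr\}.
\]

\begin{lemma}[Admissibility near the model]\label{lem:model}
There are $M$ and $\delta_0>0$ such that, for $\eps\le\delta_0$, every pair in $\cU_\eps$ is admissible with constant $M$, and its density satisfies $\sup\varrho+C_0\ell\le\frac{11}{10}$.
\end{lemma}

\begin{proof}
By \eqref{vertical},
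\[
\nabla_\eps Z=\Bigl(\nabla'\gamma,\ m_*\frac{\nu_\gamma}{|\nu_\gamma|^2}\Bigr)+O(\delta_0),
\]
and the matrix on the right has determinant $m_*$. Hence $\det\nabla Z>0$ and $\varrho=1+O(\delta_0)$ on $Z(B)$.

We have $Z(x)-Z(y)=\Lambda\,(x'-y',\eps(x_d-y_d))$, where $\Lambda$ is the mean of $\nabla_\eps Z$ on the segment $[x,y]$. If $|x'-y'|\le\eta$, then $\Lambda$ is within $C(\eta+\delta_0)$ of $(\nabla'\gamma,h\nu_\gamma/|\nu_\gamma|^2)(x')$, where $h$ is the mean of $m_*$ on the segment. So $\Lambda$ has a bounded inverse if $\eta$ and $\delta_0$ are small. With $\eta$ fixed, if $|x'-y'|\ge\eta$, then $|Z(x)-Z(y)|\ge|\gamma(x')-\gamma(y')|-C\delta_0$ is bounded below for small $\delta_0$. This gives one value of $M$ valid for all small $\delta_0$, and we then decrease $\delta_0$.
\end{proof}

We also take $\delta_0$ so small that, for pairs in $\cU_\eps$,
\begin{equation}\label{rank}
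\|\nabla'Z-\nabla'\gamma\|_\infty\le\tfrac12\min\bigl\{|\nabla'\gamma(x')\xi'|:\ x'\in B',\ |\xi'|=1\bigr\}.
\end{equation}

To keep a solution in $\cU_\eps$ we have to control $\eps^{-1}\partial_dZ$. Its normal component is fixed by the Jacobian. Its tangential component is measured by the \emph{shear}, which we write in two ways:
\[
c=(\nabla'Z)^T\partial_dZ,\qquad a=\bigl((\nabla'Z)^T\nabla'Z\bigr)^{-1}c .
\]
Indeed, if $\det\nabla Z=\eps m$, then
\begin{equation}\label{decomp}
\partial_dZ=(\nabla'Z)\,a+\eps\,m\,\frac{\nu_Z}{|\nu_Z|^2}.
\end{equation}
Assume in addition that \eqref{rank} holds and that $Z$ and $m$ are bounded in $\|\cdot\|_{k+2r}$. Subtracting $\partial_dY_\eps$ from \eqref{decomp} and using \eqref{markov}--\eqref{moser}, we get
\begin{equation}\label{closeness}
\|Z-Y_\eps\|_{k,\eps}\le C_k\bigl(\eps+\|Z-\gamma\|_{k+2r}+\|m-m_*\|_{k+r}+\eps^{-1}\|c\|_{k+r}\bigr).
\end{equation}
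Along a solution, $\partial_t\nabla Z=-H\nabla Z$ with $H$ symmetric. Hence
\begin{equation}\label{shear}
\partial_tc=2\,(\nabla'\partial_tZ)^T\partial_dZ,
\end{equation}
and both factors on the right are small.

\begin{prop}[Asymptotic profile]\label{prop:profile}
Let $(Z,m_*)$ be a solution which satisfies \eqref{regular}. Then, for every $k$,
\[
\|Z(t)-Y_\eps\|_{k,\eps}\le C_k\,\ell,\qquad t\ge0 .
\]
\end{prop}

\begin{proof}
It is enough to consider $k\ge r$ and large $t$. Then \eqref{rank} holds, and \eqref{decomp} gives $\|\partial_dZ\|_k\le C_k(\|c\|_k+\eps)$. Since $c\to0$ in $C^\infty$, equation \eqref{shear} yields
\[
\|c(t)\|_k\le\int_t^\infty\beta(\tau)\bigl(\|c(\tau)\|_k+e^{-\tau}\bigr)\,\diff\tau,\qquad\beta=C_k\|\partial_tZ\|_{k+r}.
\]
Once $\int_t^\infty\beta\le\frac12$, this implies $\sup_{\tau\ge t}\|c(\tau)\|_k\le2e^{-t}\int_t^\infty\beta$. By \eqref{closeness},
\begin{equation}\label{tail}
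\|Z(t)-Y_\eps\|_{k,\eps}\le C_k\Bigl(\eps+\int_t^\infty\|\partial_tZ\|_{k+2r}\,\diff\tau\Bigr).
\end{equation}
Thus $(Z,m_*)\in\cU_\eps$ for large $t$, and all the norms $\|Z\|_{k,\eps}$ are bounded. Proposition~\ref{prop:small} now gives $\|\partial_tZ\|_k\le C_k\ell$ for every $k$, and we insert this into \eqref{tail}.
\end{proof}

\begin{remark}[Curvature at the collapse]
Let $d=2$ and $z(\vartheta)=Z(\cos\vartheta,\sin\vartheta,t)$. Proposition~\ref{prop:profile} gives $|z'|\simeq|\sin\vartheta|+\eps$ and
\[
\det(z',z'')=\eps m_*+O\bigl((|\sin\vartheta|+\eps)(\sin^2\vartheta+\eps)\bigr).
\]
So the curvature stays bounded up to the collapse, away from the two material points which become the ends of the arc. At those points it is comparable to $e^{2t}=(1-s)^{-2}$.
\end{remark}

\section{Stability of the collapse}\label{sec:stability}

A perturbed patch collapses along curves of labels which are not known in advance. If these curves are not exactly vertical, then $\eps^{-1}c$ grows exponentially. We therefore correct the labels from time to time.

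\begin{lemma}[Removal of the shear]\label{lem:twist}
Let $\eps$ be small, and let $(Z,m)\in\cU_\eps$ satisfy $\det\nabla Z=\eps m$ and $\|a\|_L\le\eps$. There is a twist $\phi$ such that the shear $c$ of $Z\circ\phi$ is uniformly $O(\eps^2)$, and
\[
\|\phi-\id\|_{C^1(B)}\le C\eps,\qquad
\|\phi\|_{k+L+r}\le C_k\,\eps^{-L-3r}(1+\|Z\|_k)\quad\text{for all }k\ge L .
\]
\end{lemma}

\begin{proof}
Put $b=S_{1/\eps}Aa$ and
\[
\phi(x)=e^{\Omega(x)}x,\qquad\Omega=\sum_{j<d}b_j\,(e_d\otimes e_j-e_j\otimes e_d).
\]
Since $\Omega$ is antisymmetric, $|\phi(x)|=|x|$. By \eqref{smoothing} and \eqref{markov}, we have $\|b\|_{C^1}\le C\eps$ and $\|b-Aa\|_{C^1}\le C\eps^2$. Hence
\[
\phi(x)=x+(-x_db,\ b\cdot x')+O(\eps^2)\quad\text{in }C^1(B).
\]
In particular $\phi$ is a twist, and $\partial_d\phi=(-a+O(\eps^2),\,1+O(\eps))$. We also know that $\|\nabla'Z\|_{C^1}\le C$ and $\|\partial_dZ\|_{C^1}\le C\eps$. The chain rule then gives
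\[
\partial_d(Z\circ\phi)=\partial_dZ-(\nabla'Z)\,a+O(\eps^2),\qquad\nabla'(Z\circ\phi)=\nabla'Z+O(\eps).
\]
By \eqref{decomp}, the vector $\partial_dZ-(\nabla'Z)a$ has size $O(\eps)$ and is orthogonal to the columns of $\nabla'Z$. So the new shear is $O(\eps^2)$. Finally, $a$ is a smooth function of $\nabla Z$, and therefore
\[
\|b\|_{k+L+r}\le C_k\eps^{-L-3r}\|Aa\|_{k-2r}\le C_k\eps^{-L-3r}\|a\|_{k-r}\le C_k\eps^{-L-3r}(1+\|Z\|_k).
\]
The bound for $\phi$ follows from \eqref{moser}.
\end{proof}

\begin{prop}[Collapse of thin patches]\label{prop:thin}
There is $k_0=k_0(d)$ with the following property. Let $t_0$ be large in terms of $\gamma$ and $m_*$, and put $\eps_0=e^{-t_0}$. If a solution $(Z^0,m^0)$ satisfies
\begin{equation}\label{thin}
\|Z^0(t_0)-Y_{\eps_0}\|_{k_0,\eps_0}+\|m^0-m_*\|_{k_0}\le\eps_0^{3/4},
\end{equation}
then, after a change of labels, it satisfies \eqref{regular}. Its limit $\tilde\gamma$ and its weight $\tilde m$ in the new labels obey
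\[
\|\tilde\gamma-\gamma\|_L+\|\tilde m-m_*\|_L\le C\eps_0^{3/4}.
\]
\end{prop}

\begin{proof}
We set
\[
\kappa=4(L+3r)+3,\qquad k_1=r+16(\kappa+2)(L+2r),\qquad k_0=k_1+L .
\]
Let $t_i=(4/3)^it_0$ and $\eps_i=e^{-t_i}$. At each time $t_i$ with $i\ge1$ we change the labels as in \eqref{relabel}, using the twist of Lemma~\ref{lem:twist}. Let $\Phi(t)$ be the composition of the twists applied up to time $t$, let $Z(t)=Z^0(t)\circ\Phi(t)$, and let $m(t)$ be the corresponding weight. Thus $\Phi$ and $m$ are constant on each $[t_i,t_{i+1})$, and $(Z,m)$ solves \eqref{LE} there. The construction can be continued as long as
\begin{equation}\label{boot}
\|Z-Y_\eps\|_{L,\eps}+\|m-m_*\|_L\le\delta_0,\qquad\|a\|_L\le\eps,\qquad\|\nabla\Phi-\Id\|_\infty\le\tfrac12 .
\end{equation}

Suppose that \eqref{boot} holds on $[t_0,T)$, where $T\ge t_0$. If $T$ is one of the times $t_i$, $i\ge1$, then \eqref{boot} holds for the left limits at $T$, so the twist at $T$ is defined. We shall prove that \eqref{boot} holds on $[t_0,T]$ with the right-hand sides halved. By continuity, it then holds for all times. In Steps 1--3 the constants do not depend on $t_0$ or $T$.

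\smallskip
\emph{Step 1. High norms.} For $k\ge L$, let
\[
G_k=1+\|Z\|_k+\|m\|_{k+L}+\|\Phi\|_k .
\]
Between two changes of labels, $w=Z-Y_\eps$ satisfies
\[
\partial_tw=\bigl[V(Y_\eps+w,m)-V(Y_\eps,m)\bigr]+V(Y_\eps,m)-\partial_tY_\eps,\qquad\|w\|_r\le\delta_0 .
\]
Propositions~\ref{prop:small} and~\ref{prop:noloss}, together with Lemma~\ref{lem:model}, give
\[
[\partial_tw]_k\le2[w]_k+C_k(1+\|m\|_{k+L}),\qquad\|\partial_tZ\|_k\le C_kG_k .
\]
Hence $G_k(t)\le C_ke^{2(t-t_i)}G_k(t_i)$ on $[t_i,t_{i+1})$. By Lemma~\ref{lem:twist}, \eqref{markov} and \eqref{moser}, the change of labels at $t_i$ multiplies $G_k$ by at most $C_ke^{(L+3r)t_i}$. For $t\ge t_i$ we have $t_1+\dots+t_i\le4t$. We also have $C_k^{2i+1}\le C_k'e^t$, because $t\ge(4/3)^i$. Therefore
\begin{equation}\label{high}
G_k(t)\le C_k\,\eps^{-\kappa}\,G_k(t_0),\qquad t_0\le t\le T,
\end{equation}
with the same exponent $\kappa$ for all $k$. Note that $G_{k_1}(t_0)\le C$ by \eqref{thin}.

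\smallskip
\emph{Step 2. Uniform norms.} Between the changes of labels, $\|\partial_tZ\|_{C^1}\le C\ell$. By Lemma~\ref{lem:twist}, the jumps of $Z$, $\nabla Z$, $m$ and $\Phi$ at $t_i$ are uniformly $O(\eps_i)$. In particular, $\|Z-\gamma\|_{C^1}\le C\eps_0^{3/4}$, and \eqref{rank} holds on $[t_0,T]$.

Next, $\|c(t_i)\|_\infty\le C\eps_i^{7/4}$. For $i\ge1$ this follows from Lemma~\ref{lem:twist}. For $i=0$ it follows from \eqref{thin}, since $\partial_dY_\eps$ is orthogonal to the columns of $\nabla'\gamma$. By \eqref{shear}, $\|\partial_tc\|_\infty\le C\ell\eps$. As $\eps_i\le\eps^{3/4}$ on $[t_i,t_{i+1})$, we conclude that
\[
\|c\|_\infty+\|a\|_\infty\le C\eps^{21/16}.
\]

\smallskip
\emph{Step 3. Interpolation.} By \eqref{smoothing} and the choice of $k_1$, for $0\le\theta\le2$,
\[
\|f\|_\infty\le C\eps^\theta\quad\text{and}\quad\|f\|_{k_1-r}\le C\eps^{-\kappa}
\qquad\text{imply}\qquad\|f\|_{L+2r}\le C\eps^{\theta-1/16}.
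\]
We apply this with $\theta=7/8$ to $\partial_tZ$ and to the jumps of $Z$, $m$ and $\Phi$, and with $\theta=21/16$ to $c$ and $a$. The required high norms are provided by Step 1 and \eqref{moser}. Integrating in time and summing the jumps, we obtain
\begin{equation}\label{low}
\begin{gathered}
\|Z-\gamma\|_{L+2r}+\|m-m_*\|_{L+2r}+\|\Phi-\id\|_{L+2r}\le C\eps_0^{3/4},\\
\|c\|_{L+2r}+\|a\|_{L+2r}\le C\eps^{5/4}.
\end{gathered}
\end{equation}
Now \eqref{closeness} gives $\|Z-Y_\eps\|_{L,\eps}\le C\eps_0^{1/4}$. For large $t_0$, these bounds improve \eqref{boot} as claimed.

\smallskip
\emph{Step 4. Convergence.} Estimate \eqref{high} now holds for all $t\ge t_0$ and all $k\ge L$, and each $G_k(t_0)$ is finite. Repeating the interpolation with a larger index in place of $k_1$, we see that $\partial_tZ$ and the jumps are $O(\eps^{3/4})$ in every norm $\|\cdot\|_k$. Hence $Z$, $m$ and $\Phi$ converge in $C^\infty(B)$ to limits $\tilde\gamma$, $\tilde m$ and $\Phi_\infty$, and $\Phi_\infty$ is a twist. By admissibility, $\partial_d\tilde\gamma=0$ and $|\tilde\gamma(x')-\tilde\gamma(y')|\ge|x'-y'|/M$, so $\tilde\gamma$ is an embedding of $B'$.

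The maps $\Psi(t)=\Phi(t)^{-1}\circ\Phi_\infty$ converge to the identity in $C^\infty(B)$. The solution $Z^0(t)\circ\Phi_\infty=Z(t)\circ\Psi(t)$ has weight $\tilde m$ and converges to $\tilde\gamma$. Its time derivative $\partial_tZ\circ\Psi$ is $O(\eps^{3/4})$ in every $C^k$. Thus it satisfies \eqref{regular}, and the last assertion follows from \eqref{low}.
\end{proof}

\stability*

\begin{proof}
Let $(Z,m_*)$ be the solution with datum $Z_0$. By Proposition~\ref{prop:profile}, for all large $t_0$,
\[
\|Z(t_0)-Y_{\eps_0}\|_{k_0,\eps_0}\le\tfrac12\eps_0^{3/4}.
\]
Fix such a $t_0$ and put $k_*=k_0+L+1$. Let $(Z^0,m^0)$ be a solution with $\|Z^0(0)-Z_0\|_{C^{k_*}}\le\delta$, so that $\|m^0-m_*\|_{k_0+L}\le C\delta$. The difference $w=Z^0-Z$ satisfies
\[
\partial_tw=V(Z+w,m^0)-V(Z,m^0)+R,\qquad R=V(Z,m^0)-V(Z,m_*).
\]
On the compact interval $[0,t_0]$, the pairs $(Z(t),m_*)$ and all pairs close to them in $\|\cdot\|_L$ are admissible with a fixed constant. There we have $\|R\|_\infty\le C\delta$ by Lemma~\ref{lem:pointwise}, and $\|R\|_{k_0+1}\le C$ by Proposition~\ref{prop:small}. Hence $\|R\|_{k_0}\to0$ uniformly as $\delta\to0$. Corollary~\ref{cor:gronwall} and a continuity argument show that $\|w(t_0)\|_{k_0}\to0$.

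So \eqref{thin} holds for small $\delta$, and Proposition~\ref{prop:thin} applies. The norm $\|\cdot\|_L$ controls the $C^2$ norm, and $\tilde g$ is twice the vertical average of $\tilde m$. Thus $(\tilde\gamma,\tilde g)$ is within $\eta$ of $(\gamma,g)$ if $t_0$ was chosen large enough. The assertion on ellipsoids is Proposition~\ref{prop:ellipsoid}.
\end{proof}

\section{General regular measures}\label{sec:general}

We now solve \eqref{LE} backwards from the collapse. Here the numerical value of the constant in Proposition~\ref{prop:noloss} matters: errors grow at a rate close to $1$, whereas the error of the first approximation decays at a rate close to $2$.

\classification*

\begin{proof}
\emph{Existence.} Let $\mu$ be given by \eqref{measure} and take $m_*=g/2$. For large $t$ we define
\[
U(t)=\gamma-\int_t^\infty V(Y_\eps,m_*)\big|_{\eps=e^{-\tau}}\,\diff\tau .
\]
By Proposition~\ref{prop:small}, $\|U-\gamma\|_k\le C_k\ell$. The density of $(Y_\eps,m_*)$ is $1+O(\eps)$ on $Y_\eps(B)$, and $\nu_{Y_\eps}=\nu_\gamma+O(\eps)$. Hence \eqref{strain} shows that
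\[
f:=\partial_dV(Y_\eps,m_*)+\partial_dY_\eps=(\Id-H)\,\partial_dY_\eps
\]
is uniformly $O(\eps\ell)$. All the norms $\|f\|_k$ are bounded, so interpolation gives $\|f\|_k\le C_k\eps^{15/8}$. Since $\partial_dY_\eps$ is proportional to $e^{-t}$, we have $\partial_d(U-Y_\eps)=-\int_t^\infty f\,\diff\tau$. By \eqref{vertical},
\begin{equation}\label{approx}
\|U-Y_\eps\|_{k,\eps}\le C_k\,\eps^{7/8}.
\end{equation}

Let $t_0$ be large. For $T>t_0$, let $(Z_T,m_T)$ be the solution with $Z_T(T)=U(T)$. By \eqref{approx}, its weight $m_T=e^T\det\nabla U(T)$ satisfies $\|m_T-m_*\|_k\le C_ke^{-7T/8}$. The difference $w=Z_T-U$ vanishes at time $T$, and
\[
\partial_tw=V(U+w,m_T)-V(U,m_T)+R,\qquad R=V(U,m_T)-V(Y_\eps,m_*).
\]
On $[t_0,T]$, Lemma~\ref{lem:pointwise} gives $\|R\|_\infty\le C\ell\eps^{7/8}$, and Proposition~\ref{prop:small} bounds all the norms $\|R\|_k$. Hence $\|R\|_k\le C_k\eps^{3/2}$. As long as $(Z_T,m_T)$ stays in $\cU_\eps$ on $[t,T]$, we may apply Corollary~\ref{cor:gronwall} with $\lambda_1=\frac65$. It gives
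\[
\|w(t)\|_k\le C_k\int_t^Te^{\frac65(\tau-t)}e^{-\frac32\tau}\,\diff\tau\le C_k\,\eps^{3/2}.
\]
Together with \eqref{approx}, this yields
\begin{equation}\label{backward}
\|Z_T-Y_\eps\|_{k,\eps}\le C_k\,\eps^{1/2},
\end{equation}
with constants independent of $t_0$ and $T$. If $t_0$ is large, the case $k=L$ prevents the solution from leaving $\cU_\eps$. So \eqref{backward} holds on $[t_0,T]$ for every $k$, and $\|\partial_tZ_T\|_k\le C_k\ell$ there by Proposition~\ref{prop:small}.

By the Arzel\`a--Ascoli theorem, along a sequence $T\to\infty$ the maps $Z_T$ converge in $C^\infty(B)$, locally uniformly in $t\ge t_0$. The limit $Z$ solves \eqref{LE} with weight $m_*$ and obeys the same bounds. We extend it back to $t=0$ by Proposition~\ref{prop:global}. It satisfies \eqref{regular}, and its limit measure is $\mu$.

\smallskip
\emph{Uniqueness.} Let $(Z,m)$ and $(\tilde Z,\tilde m)$ satisfy \eqref{regular}, with limits $\gamma$ and $\tilde\gamma$ and with the same limit measure. We first match their labels. The skeletons coincide, so $\psi=\tilde\gamma^{-1}\circ\gamma$ is a diffeomorphism of $B'$. The quotient $J=(1-|\psi|^2)/(1-|x'|^2)$ is smooth and positive. Thus
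\[
x\longmapsto\bigl(\psi(x'),\ \pm x_d\sqrt{J(x')}\bigr)
\]
is a diffeomorphism of $B$, which preserves the orientation for one choice of sign. After relabeling $\tilde Z$ with it, we have $\tilde\gamma=\gamma$, and then $m-\tilde m$ has zero vertical average.

Next we use Moser's argument \cite{Mo1}. The function $h=x_dA(m-\tilde m)$ takes the same value $h_0(x')$ at the two ends of each vertical chord of $B$. The function $h_0$ is smooth, being the vertical average of $\partial_d(x_dh)$. Put
\[
m_\tau=(1-\tau)m+\tau\tilde m,\qquad\xi_\tau=\frac{h-h_0}{m_\tau}\,e_d,\qquad0\le\tau\le1 .
\]
The field $\xi_\tau$ vanishes on $\partial B$, and $\partial_\tau m_\tau+\operatorname{div}(m_\tau\xi_\tau)=0$. Its time-one map $\phi$ preserves $x'$ and satisfies $(\tilde m\circ\phi)\det\nabla\phi=m$. After relabeling again, we may assume that $\tilde\gamma=\gamma$ and $\tilde m=m$.

The two solutions now have the same model $Y_\eps$. By Proposition~\ref{prop:profile}, they lie in $\cU_\eps$ for large $t$, and $w=Z-\tilde Z$ satisfies $\|w\|_{r,\eps}\le C\ell$. Lemma~\ref{lem:pointwise} gives $\|\partial_tw\|_\infty\le C\ell^2$, and hence $\|w\|_\infty\le C\ell^2$. By \eqref{L2lip}, for large $t$ and $T>t$,
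\[
\|w(t)\|_{L^2(m)}\le e^{\frac{11}{10}(T-t)}\|w(T)\|_{L^2(m)}\le C(1+T)^2e^{-\frac9{10}T}.
\]
Letting $T\to\infty$, we get $Z(t)=\tilde Z(t)$ for large $t$, and therefore for all $t$.
\end{proof}

To finish, we apply Theorem~\ref{thm:classification} to skeletons which nearly fill a region of space. We compare the resulting patches with a classical solution by the modulated energy method, for which we refer to \cite{Du}.

\density*

\begin{proof}
Choose a nonzero $\sigma_0\in C_c^\infty(\R^d)$ with $0\le\sigma_0<1$ and $\|\sigma_0-\chi_E\|_{L^1}<\eta$. By \cite{BLL}, the solution $\sigma_s$ of \eqref{divform} with this datum stays H\"older continuous and compactly supported, locally uniformly for $s<1/\max\sigma_0$. In particular, $v_\sigma=K*\sigma_s$ is uniformly Lipschitz for $0\le s\le1$. For a compactly supported signed measure $\omega$ with zero mass and finite energy, put
\[
\cE(\omega)=-\iint N(x-y)\,\diff\omega(x)\,\diff\omega(y)=\int|\nabla N*\omega|^2\,\diff x .
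\]

Let $\mu$ be a regular measure with the same mass as $\sigma_0$, and let $D_0$ be given by Theorem~\ref{thm:classification}. Put $\rho_s=e^t\chi_{D_t}$ and $u=N*(\rho_s-\sigma_s)$. Then $\partial_s\Delta u=-\operatorname{div}(v_\sigma\Delta u-\rho_s\nabla u)$. Integrating by parts, for $s<1$,
\[
\frac12\frac{\diff}{\diff s}\cE(\rho_s-\sigma_s)
=\int\rho_s|\nabla u|^2+\int\nabla v_\sigma:\bigl(\nabla u\otimes\nabla u-\tfrac12|\nabla u|^2\Id\bigr)
\ge-C\,\cE(\rho_s-\sigma_s).
\]
For large $t$ we have $|Z(x,t)-Z(y,t)|\ge|x'-y'|/M$, and $N$ is locally integrable on $\R^{d-1}$. By dominated convergence in the labels, $\cE(\rho_s-\sigma_s)\to\cE(\mu-\sigma_1)$ as $s\to1$. Hence
\begin{equation}\label{weakstrong}
\cE(\chi_{D_0}-\sigma_0)\le C\,\cE(\mu-\sigma_1),
\end{equation}
where $C$ depends only on $\sigma_0$.

We claim that the right-hand side can be made arbitrarily small. Let $\sigma_1$ be supported in $\{|y|\le R/2\}$. For integers $j\ge1$ we define, on $B'$,
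\[
\gamma_j(x')=R\,(x',\sin jx_1),\qquad f_j(x')=\pi R^d\,\sigma_1(\gamma_j(x'))\,|\cos jx_1| .
\]
Averaging over the fast variable $jx_1$ shows that $\mu_j=(\gamma_j)_\#(f_j\,\diff x')$ converges weakly to $\sigma_1\,\diff y$. A ball of radius $h\le R$ meets at most $C(1+jh)$ monotone branches of the graph, and each of them contributes mass at most $Ch^{d-1}/j$. So the ball has $\mu_j$-measure at most $Ch^{d-1}$, uniformly in $j$. The contribution of $|x-y|<h$ to the energy is therefore uniformly small for small $h$. After normalizing the masses, we conclude that $\cE(\mu_j-\sigma_1)\to0$. Each $f_j$ is continuous, nonnegative and vanishes near $\partial B'$. It is thus a uniform limit of functions $g\sqrt{1-|x'|^2}$ with the same integral and with $g$ smooth and positive. This proves the claim.

By \eqref{weakstrong}, there are regularly collapsing domains $D_0^j$, of volume $\int\sigma_0$, whose characteristic functions converge to $\sigma_0$ in the sense of distributions, and hence weakly-$*$ in $L^\infty$. Then
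\[
|D_0^j\,\triangle\,E|=|D_0^j|+|E|-2|D_0^j\cap E|\longrightarrow
\int\sigma_0+|E|-2\int_E\sigma_0=\|\sigma_0-\chi_E\|_{L^1}<\eta .\qedhere
\]
\end{proof}

\end{document}
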